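\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Shock Waves of Arbitrary Strength\\ in a Viscous Parton Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shock waves in a gas of massless partons are seen in cascade simulations, whereas Israel--Stewart hydrodynamics loses its continuous shock profile above a critical speed. We prove that the nonlinear relativistic Boltzmann equation has a nonnegative steady shock profile for every shock speed between the speed of sound and the speed of light. The result holds for binary isotropic scattering with a constant cross section, and more generally for any continuous differential cross section bounded between two positive constants. The distribution function has no jump, and it tends to the ideal shock as the mean free path goes to zero. The proof uses neither a moment closure nor an expansion in the shock strength.
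\end{abstract}

\section{Introduction: Steady Shock Waves within\\ Relativistic Parton Transport}

The collective flow observed in heavy ion collisions indicates a quark gluon plasma of small shear viscosity, in which shock waves may form. Bouras et al.\ \cite{Bo08} studied this question with the parton cascade BAMPS \cite{XG05}, mostly for massless gluons with binary isotropic collisions. For two choices of initial temperatures they found dissipative shocks, and they observed the approach to the ideal solution at small mean free path. Later simulations compared the cascade with viscous hydrodynamics \cite{Bo10}.

For strong shocks the hydrodynamic description fails. Israel--Stewart theory has no smooth profile once the shock outruns its characteristic speed \cite{OH90,OD26}. With relaxation time coefficients this happens at $v^2=3/5$, and one further moment moves the limit to $v^2\approx0.74$ \cite{Ca22}. Calzetta \cite{Ca22} showed that the linearized relaxation time equation has a decaying upstream tail at every speed. This leaves open whether a nonlinear solution joins the two sides.

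Existence theorems for Boltzmann shock profiles concern weak nonrelativistic shocks, from Caflisch and Nicolaenko \cite{CN82} through \cite{LY04,MZ09} to the recent work \cite{DLZ26}. Strong kinetic shocks have been constructed for discrete velocity models \cite{Ca79} and for relaxation models of a scalar conservation law \cite{Go98}. For the relativistic Boltzmann equation there are steady solutions in a slab \cite{JY25} and, near equilibrium, in a half space \cite{WLJ24}. Here we construct shocks of every strength for the massless gas. To our knowledge this is the first such result for a Boltzmann collision integral with continuous momenta.

We work in the rest frame of the shock, with fixed units of energy and length. All distributions are symmetric about the $z$ axis, and constant phase space factors are absorbed in $f$. Put $E=|\mathbf p|$ and $\mu=p_z/E$. For a collision $p+p'\to k+k'$ let
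$$
P=p+p',\qquad s=P^2,\qquad B=1-\hat{\mathbf p}\cdot\hat{\mathbf p}'=\frac{s}{2EE'},
$$
and write $F=f(p)f(p')$, $F_*=f(k)f(k')$. The bracket $\av{\cdot}$ is the isotropic average over the direction $\omega$ of $k$ in the center of mass frame. The steady Boltzmann equation reads
\begin{equation}\label{BE}
\mu\,\partial_z f=Q(f)=\int d^3p'\,B\,\av{b\,(F_*-F)} ,
\end{equation}
where $b(s,\cos\vartheta)=4\pi\,d\sigma/d\Omega$. We assume that $b$ is continuous and lies between two positive constants. The isotropic model with constant cross section is $b=\sigma$. Rescaling $z$, we may take $1\le b\le\bar b$.

Integrals without a differential are over $d^3p$. A J\"uttner state is $M\propto\exp[-\gamma(E-vp_z)/T]$ with $\gamma=(1-v^2)^{-1/2}$. If $n$ is its rest density, its fluxes of number, energy and momentum are
\begin{equation}\label{flux}
(j,q,\Pi)=\int\mu\,(1,E,p_z)M=\big(n\gamma v,\ 4nT\gamma^2v,\ nT\gamma^2(1+3v^2)\big).
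\end{equation}
Since $q/\Pi=4v/(1+3v^2)$, every triple with
\begin{equation}\label{range}
j>0,\qquad 0<\Pi<q<2\Pi/\sqrt3
\end{equation}
belongs to exactly two J\"uttner states, and both depend continuously on it. One is supersonic, with $1/\sqrt3<v_1<1$, and the other has $v_2=1/(3v_1)$. These are the Rankine--Hugoniot pairs. Their pressure ratio $(9v_1^2-1)/[3(1-v_1^2)]$ takes every value above one.

We write $\|f\|=\int(1+E)|f|$ and $\|f\|_1=\int|f|$.

\begin{theorem}
Let $M_1$ be any J\"uttner state with $1/\sqrt3<v_1<1$, and let $M_2$ be its Rankine--Hugoniot partner. There is a function $f(z,\mathbf p)\ge0$ with the following properties.
\begin{enumerate}
\item[(i)] $\sup_x\int_x^{x+1}\|f(z)\|^2dz<\infty$, and for all $x,y$
$$\mu f(y)-\mu f(x)=\int_x^yQ(f(z))\,dz .$$
In particular $\mu f(z)$ is continuous in the norm $\|\cdot\|$, and $f(\cdot,\mathbf p)$ can be taken continuous for almost every $\mathbf p$.
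\item[(ii)] With $i=1$ for $x\to-\infty$ and $i=2$ for $x\to+\infty$,
$$\|\mu(f(x)-M_i)\|+\int_x^{x+1}\|f(z)-M_i\|\,dz\longrightarrow0 .$$
\end{enumerate}
\end{theorem}

The profile is obtained from long slabs. The state $M_1$ is injected from the left. The amplitude injected from the right is tuned until the solution at $z=0$ differs from $M_1$ by a small prescribed amount. The sign of a relative entropy flux then forces the limit to be a shock whose upstream state is exactly $M_1$. Section 2 derives the estimates on the collision term that make this limit possible, and Section 3 carries out the construction.

Several tools are borrowed. Slab approximations with a normalization and a degree argument are familiar from flame fronts \cite{BNS85}. The use of entropy production for compactness in steady problems, and of a density weighted coordinate, follows Arkeryd and Nouri \cite{AN98}. Entropy flux inequalities were used to restrict far field states in \cite{BGH01}.

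\section{Entropy Production and Momentum Isotropization}

The transport term in (\ref{BE}) gives no control over partons with $\mu\approx0$, which move along the front. In addition, collinear partons do not collide, and energy could escape to very hard partons. The estimates of this section exclude these effects. They concern a single function $f(\mathbf p)\ge0$.

The measure $d\Gamma=B\,d^3p\,d^3p'\,d\omega/4\pi$ and the function $b$ are invariant under $(p,p')\leftrightarrow(k,k')$ and under $(p,k)\leftrightarrow(p',k')$. Define
$$
(\rho,e,m)=\int(1,E,E^2)f,\qquad
\nu=\int Bf(p')\,d^3p'=\rho-\mu\int\mu'f(p')\,d^3p',
$$
$$
G=\int\nu E^2f,\qquad D=\frac14\int(F-F_*)\ln\frac{F}{F_*}\,d\Gamma .
$$
Thus $\nu$ and $D$ are the collision rate and the entropy production for $b=1$. We have $\int F\,d\Gamma\le\rho^2$, and $\nu\ge\rho/2$ for $|\mu|\le1/2$. The inequality $(x-y)^2\le\frac12(x+y)(x-y)\ln(x/y)$ and Cauchy--Schwarz give
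\begin{equation}\label{QD}
\bar b^{-1}\|Q\|_1\le\int|F-F_*|\,d\Gamma\le2\rho\sqrt D,\qquad
\|Q\|\le C\sqrt{(\rho^2+G)D}.
\end{equation}
For the second bound one replaces $1+E$ by the invariant weight $1+P^0$.

For any $\psi(p,p')\ge0$, integrate $F\psi\le F_*(\exp\psi-1)+F\ln(F/F_*)-F+F_*$. By the symmetry of $d\Gamma$,
\begin{equation}\label{pair}
\int F\psi\,d\Gamma\le\int F\,\av{\exp\psi(k,k')-1}\,d\Gamma+2D .
\end{equation}
So a configuration that collisions seldom produce can be common only if $D$ is large.

We first need the distribution of the collision products. Below, Pr is the probability belonging to $\av\cdot$, and $U=\{P:P^0>0,\ s>0,\ P_\perp\ne0\}$. Part (c) is an elementary analogue of Lions' compactness of the gain term \cite{Li94}.

\begin{lemma}\label{kin}
(a) For $s>0$ and $t>0$,
$$\av{k^0k'^0}\ge(P^0)^2/6,\qquad\av{(P^0/k^0)^{1/3}}\le3/2,$$
$$\Pr\big(\min(k^0,k'^0)\le tP^0\big)\le2t,\qquad \Pr(|\mu_k|\le t)\le2tP^0/\sqrt s .$$
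(b) For $P\in U$ the pair $(k^0,k_z)$ has a probability density whose $L^{3/2}$ norm is $C(\sqrt s\,|P_\perp|)^{-1/3}$.

\noindent(c) The gain term is $Q^+(f)=\iint BF\,S\,d^3p\,d^3p'$. Here $S\in L^1(\mathbb R^3)$ has norm at most $\bar b$, is supported in $k^0\le P^0$, and depends continuously on $P\in U$ and on the center of mass direction of $p$. If $f_i\rightharpoonup f$ weakly in $L^1$, then $Q^+(f_i)\to Q^+(f)$ strongly, $\nu_i\to\nu$ uniformly, and $Q(f_i)\rightharpoonup Q(f)$.
\end{lemma}

\begin{proof}
For a four-vector $\ell$ with spatial part $\boldsymbol\ell_*$ in the center of mass frame,
$$\ell\cdot k=\tfrac12\ell\cdot P-\tfrac12\sqrt s\,\boldsymbol\ell_*\cdot\omega,\qquad
\boldsymbol\ell_*\cdot\boldsymbol\ell'_*=(\ell\cdot P)(\ell'\cdot P)/s-\ell\cdot\ell' .$$
Each component of $\omega$ is uniform on $[-1,1]$. Hence $k^0/P^0$ is uniform on a subinterval of $[0,1]$ centered at $1/2$, and $k_z$ is uniform on an interval of length $(P_z^2+s)^{1/2}$. For the first three bounds in (a) the full interval $[0,1]$ is the worst case. The fourth follows because $|\mu_k|\le t$ implies $|k_z|\le tP^0$.

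The two vectors $\boldsymbol\ell_*$ belonging to $k^0$ and $k_z$ have Gram determinant $P_\perp^2/s$. The projection of $\omega$ onto their plane has density $(2\pi)^{-1}(1-r^2)^{-1/2}$ on the unit disc, which lies in $L^{3/2}$. The pair $(k^0,k_z)$ is an affine image of this projection, with Jacobian $\sqrt s\,|P_\perp|/4$. This proves (b).

Since $Q^+$ is axially symmetric and $d^3k=2\pi k^0dk^0dk_z$, we obtain $S$ by weighting $\omega$ with $b$ in this construction and dividing by $2\pi k^0$. The weight and the invertible affine map vary continuously, so $S$ is continuous in $L^1$.

If $f_i\rightharpoonup f$, the products $F_i$ are uniformly integrable and tight, and $F_i\rightharpoonup F$ in $L^1(\mathbb R^6)$. Approximate the bounded $L^1$-valued function $BS$ almost everywhere by uniformly bounded simple functions. By Egorov's theorem the error in $Q^+(f_i)$ is small uniformly in $i$. For a simple function the convergence is strong. The assertions about $\nu_i$ and the loss term follow directly from weak convergence.
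\end{proof}

The next estimate bounds the density by the flux through a plane.

\begin{lemma}\label{graze}
For every $\lambda>0$ there is $C_\lambda$ such that every integrable $f\ge0$ obeys
$$\rho^2\le C_\lambda\Big(\int|\mu|f\Big)^2+16D/\lambda .$$
\end{lemma}

\begin{proof}
For $0<t\le1/2$ let $A$ be the set of pairs with $\min(E,E')\le tP^0$, together with those having both $|\mu|\le t^2$ and $\sqrt s\ge tP^0$. By Lemma \ref{kin}(a), $\Pr((k,k')\in A)\le4t$. A pair outside $A$ with $|\mu|\le t^2$ has $B\le t^2/[2t(1-t)]\le t$. Therefore (\ref{pair}) with $\psi=\lambda\one_A$ gives
$$
\frac\rho2\Big(\rho-t^{-2}\int|\mu|f\Big)\le\int_{|\mu|\le t^2}\nu f
\le\Big(1+\frac{4\exp\lambda}{\lambda}\Big)t\rho^2+\frac{2D}\lambda .
$$
Choose $t$ so that the coefficient of $\rho^2$ on the right is at most $1/4$. Young's inequality gives the claim with $C_\lambda=4t^{-4}$.
\end{proof}

Let $\K_R$ be the set of $f\ge0$ with $\rho,m,D\le R$ and $\int|p_\perp|f\ge1/R$. The last condition keeps $f$ away from a beam along the axis.

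\begin{lemma}\label{comp}
$\K_R$ is relatively weakly compact in $L^1$. On $\K_R$, for all $K>0$,
\begin{equation}\label{peak}
\int f\ln_+(f/K)\le C_R\,(D+K^{-2/15}).
\end{equation}
If $f_i\in\K_R$ and $D(f_i)\to0$, then a subsequence converges in $\|\cdot\|$ to a J\"uttner state.
\end{lemma}

\begin{proof}
Constants in this proof depend on $R$. Put $r=1/(4R^2)$ and $\Omega=\{|p_\perp|\ge r,\ E\le1/r\}$. From $\int|p_\perp|f\le r\rho+rm+r^{-1}\int_\Omega f$ we get $\int_\Omega f\ge r/(2R)$.

Given $p$, let $\Omega(p)$ consist of those $p'\in\Omega$ whose azimuth relative to $p$ lies in $[\pi/3,\pi/2]$. By axial symmetry it carries $1/12$ of the mass in $\Omega$. For $p'\in\Omega(p)$,
$$
P^0\ge|P_\perp|\ge r,\qquad B\ge1-\sqrt{1-\tfrac34(1-\mu'^2)}\ge\tfrac38r^4,\qquad s\ge cE .
$$
In particular $\nu\ge c>0$. Now consider
$$
X_1=\Big(\frac{P^0}{KE}\Big)^{1/3},\qquad
X_2=\Big(\frac{Ef(p)\sqrt s\,|P_\perp|}{K}\Big)^{1/3}.
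$$
Both satisfy $\av{X_i(k,k')}\le CK^{-1/3}$. For $X_1$ this is Lemma \ref{kin}(a). For $X_2$ it follows from Lemma \ref{kin}(b), H\"older's inequality and $\int Ef\,dE\,dp_z=\rho/2\pi$. Thus (\ref{pair}) yields
$$\int F\ln_+X_i\,d\Gamma\le CK^{-1/3}+2D .$$
For $p'\in\Omega(p)$ we have $X_1^{9/2}X_2^3\ge cf(p)K^{-5/2}$. Restricting the integrals to these pairs and renaming $K$ gives (\ref{peak}). With the bound on $m$, the Dunford--Pettis theorem gives weak compactness.

Suppose $D(f_i)\to0$ and, along a subsequence, $f_i\rightharpoonup f$. Then $\int|p_\perp|f\ge1/R$. Apply (\ref{QD}) and Lemma \ref{kin}(c) to the operator with $b=1$. They show that $\nu_if_i=Q^+(f_i)-Q(f_i)$ converges strongly. Since $\nu_i\to\nu\ge c$ uniformly, $f_i\to f$ in $L^1$. The bound on $m$ improves this to convergence in $\|\cdot\|$. By (\ref{QD}) the limit obeys $F=F_*$ almost everywhere.

It remains to identify $f$. We adapt Perthame's transform argument for Maxwellians (see \cite{Vi02}). The measure $F\,d^3p\,d^3p'/(EE')$ is isotropic in the center of mass frame at fixed $P$. By Lemma \ref{kin}(a), $\av{(k^0)^2+(k'^0)^2}\le4\av{k^0k'^0}$. Integration against this measure gives $2e\int f/E\le4\rho^2$. Hence
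$$Z(\xi)=\int\exp(-\xi\cdot p)\,f/E$$
is finite and smooth for future timelike $\xi$, and $-\partial Z$ is future timelike. Next integrate the identity
$$\av{(k-k')^\alpha(k-k')^\beta}=\tfrac13(P^\alpha P^\beta-s\,g^{\alpha\beta})$$
against the same measure with weight $\exp(-\xi\cdot P)$. The result is
$$Z\,\partial_\alpha\partial_\beta Z=2\,\partial_\alpha Z\,\partial_\beta Z-\tfrac12g_{\alpha\beta}(\partial Z)^2 .$$
For $y=1/Z$ this says $\partial_\alpha\partial_\beta y=g_{\alpha\beta}(\partial y)^2/(2y)$. By the symmetry of third derivatives, the positive factor $(\partial y)^2/(2y)$ is a constant $2A$. It follows that $y=A(\xi+\xi_0)^2$ for some $\xi_0$, with $\xi+\xi_0$ future timelike. The bound $(\partial Z)^2\le\rho^2$ keeps $(\xi+\xi_0)^2$ away from zero as $\xi\to0$, so $\xi_0$ is future timelike. Uniqueness of the Laplace transform gives $f\propto\exp(-\xi_0\cdot p)$. By axial symmetry $\xi_0$ has no transverse part.
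\end{proof}

The last estimate is of Povzner type \cite{Po62}. A hard parton loses energy when it meets a softer one. Two partons of similar energy that move along the front are scattered out of it. A weight peaked at $\mu=0$ registers both effects.

\begin{lemma}\label{pov}
There is a weight $W=E^2w(\mu)$ with $1/4\le w\le1$ such that, whenever $\rho,m<\infty$,
$$\int WQ(f)\le-cG+Ce\int E\mu^2f .$$
The constants $c,C>0$ depend only on $\bar b$.
\end{lemma}

\begin{proof}
Take $w=\max(1/4,\,1-|\mu|/t)$, with $0<t<1$ to be fixed, and put $\kappa=1/(3\bar b)$. Let $\av\cdot_b=\av{b\,\cdot}/\av b$. Its density with respect to $\av\cdot$ lies in $[1/\bar b,\bar b]$. Lemma \ref{kin}(a) therefore gives
\begin{equation}\label{split}
\av{(k^0)^2+(k'^0)^2}_b\le(1-\kappa)(E+E')^2 .
\end{equation}
By symmetry,
$$\int WQ=\iint_{E'\le E}F\av bB\Delta\,d^3p\,d^3p',\qquad
\Delta=\av{W(k)+W(k')}_b-W(p)-W(p').$$
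We claim that for $E'\le E$
\begin{equation}\label{claim}
B\Delta\le-\frac\kappa8BE^2+C_tEE'(\mu^2+\mu'^2)+C_0tE^2\one_{|\mu|\le1/2},
\end{equation}
with $C_0$ independent of $t$. There are three cases.

First let $\max(|\mu|,|\mu'|)>\kappa t/4$. From $p\cdot k\le p\cdot P=p\cdot p'$ we get $k^0|\hat{\mathbf k}-\hat{\mathbf p}|^2\le4E'$, and likewise for $k'$. Replacing $w(\mu_k)$ and $w(\mu_{k'})$ by $w(\mu)$ thus costs at most $C_tE^{3/2}E'^{1/2}$. By (\ref{split}),
$$\Delta\le-\frac\kappa4E^2+C_tE^{3/2}E'^{1/2}\le-\frac\kappa8E^2+C_t'EE' .$$
This implies (\ref{claim}), since $\mu^2+\mu'^2\ge(\kappa t/4)^2$.

In the other two cases $|\mu|,|\mu'|\le\kappa t/4$, so $w(\mu),w(\mu')\ge1-\kappa/4$. If $E'\le\kappa E/8$, then
$$\Delta\le\big[(1-\kappa)(1+\kappa/8)^2-1+\kappa/4\big]E^2\le-\kappa E^2/8 .$$
If $E'>\kappa E/8$, use $w\le1/4+\one_{|\mu|\le t}$ and Lemma \ref{kin}(a) to obtain
$$\Delta\le-\Big(\frac12-\frac\kappa4\Big)(E^2+E'^2)+\frac{4\bar b\,t\,(P^0)^3}{\sqrt s}.$$
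Here $BP^0/\sqrt s\le P^0/\sqrt{EE'}\le2\sqrt{8/\kappa}$, which proves (\ref{claim}).

After integration, the first term of (\ref{claim}) contributes at most $-\kappa G/16$. The last contributes at most $\bar bC_0t\rho\int_{|\mu|\le1/2}E^2f\le2\bar bC_0tG$. It is absorbed when $t$ is small.
\end{proof}

\section{Construction of Strong Dissipative Shocks}

Fix $M_1$ and define
$$
h(f)=f\ln\frac f{M_1}-f+M_1\ge0,\qquad\Phi(f)=\int\mu\,h(f),
$$
$$
d(f)=\Big|\int(\mu,\,\mu E,\,\mu p_z,\,|\mu|)\,(f-M_1)\Big| .
$$
The first three entries of $d$ are conserved fluxes. The fourth distinguishes the two sides of a shock.

\begin{lemma}\label{states}
There is $\delta\in(0,1)$ such that every flux triple at distance at most $\delta$ from that of $M_1$ satisfies (\ref{range}), and its supersonic and subsonic states $M_1'$, $M_2'$ obey
$$\Phi(M_1')>0\ \text{ unless }M_1'=M_1,\qquad\Phi(M_2')<0,\qquad d(M_2')>\delta .$$
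\end{lemma}

\begin{proof}
Write $M_1'=M_1\exp\phi$, where $\phi$ is affine in $(E,p_z)$ with small coefficients. Then $\Phi(M_1')=\frac12\int\mu\phi^2M_1$ up to third order in these coefficients. In the rest frame variables of $M_1$, the measure $\mu\,d^3p$ becomes $\gamma_1(\mu+v_1)\,d^3p$, and $\phi=y(E)+\alpha p_z$. In that frame
$$\Big|\int\mu\phi^2M_1\Big|=\frac23\Big|\alpha\int yE\,M_1\Big|\le\frac1{\sqrt3}\int\phi^2M_1 .$$
Since $v_1>1/\sqrt3$, the quadratic form is positive definite. This proves the first assertion.

For a J\"uttner state, (\ref{flux}) gives $\int\mu M\ln M=j\,[\ln(n/8\pi T^3)-3]$. At fixed fluxes, $n/T^3\propto1/(v-v^3)$. Therefore
$$\Phi(M_2)=j\ln\frac{v_1-v_1^3}{v_2-v_2^3}<0 ,$$
because $v_1v_2=1/3$ implies $(v_1-v_1^3)-(v_2-v_2^3)=-(v_1-v_2)^3$. Also $\int|\mu|M=j(1+v^2)/(2v)$ is strictly decreasing in $v$ at fixed $j$, so $d(M_2)>0$. The other two assertions follow by continuity.
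\end{proof}

We now solve a regularized slab problem. For an integer $L\ge2$, replace $\mu$ in the transport term by
$$a=\operatorname{sgn}(\mu)\max(|\mu|,1/L).$$
Let $\Phi_L$ and $d_L$ denote $\Phi$ and $d$ with the factor $\mu$ replaced by $a$. The collision term is unchanged, so Section 2 still applies. Fix $\Theta>1$ with $\Theta\int_{\mu<0}E\mu^2M_1>1+\int EM_1$.

\begin{lemma}\label{slab}
There are $\theta\in[1,\Theta]$ and a solution $f\ge0$ of
\begin{equation}\label{slabeq}
a\,\partial_xf=\frac{Q(f)}{1+\rho}\ \text{ on }[-L,L],\qquad
f(-L)\big|_{\mu>0}=M_1,\quad f(L)\big|_{\mu<0}=\theta M_1,
\end{equation}
with $\rho$ and $m$ bounded on the slab and with $d_L(f(0))=\delta$. Moreover
\begin{equation}\label{H}
-\int h(\Theta M_1)\le\Phi_L\le0,\qquad\partial_x\Phi_L\le-\frac D{1+\rho}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{A compact map.} First multiply $b$ by a continuous, axially symmetric cutoff $0\le\chi(P)\le1$ with compact support in $U$. This preserves the collision symmetries. Write the resulting operator as $Q_\chi(f)=Q_\chi^+(f)-\nu_\chi[f]f$.

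Let $X$ be the Banach space of pairs $(g,\theta)$, where $\theta$ is real and $g$ is a continuous function of $x\in[-L,L]$ with values in the axially symmetric functions normed by $\|\cdot\|$. For $\lambda\in[0,1]$ define $T_\lambda(g,\theta)=(f,\theta')$ by
$$
\theta'=1-\lambda+\lambda\big[\theta+\delta-d_L(g(0))\big]_{[1,\Theta]},\qquad
a\,\partial_xf=\lambda\,\frac{Q^+_\chi(g_+)-\nu_\chi[g_+]f}{1+\rho[g_+]} .
$$
The subscript denotes the nearest point of $[1,\Theta]$. The inflow is that of (\ref{slabeq}) with amplitude $\theta'$.

For each $\mathbf p$ this is a linear ordinary differential equation, solved by an integrating factor. Its solution is nonnegative and depends continuously on $(g,\theta,\lambda)$. Let $g$ range over a bounded set. By Lemma \ref{kin}(c) the source at each $x$ lies in a fixed compact set for $\|\cdot\|$. The damping rate lies in a fixed compact subset of $L^\infty$, since $B\chi\av b$ is uniformly continuous in $(E,\hat{\mathbf p},E',\hat{\mathbf p}')$ and vanishes at large energies. We have $|a|\ge1/L$, and integration in $x$, exponentiation and multiplication preserve relative compactness. So the values $f(x)$ lie in a compact set. They are also uniformly Lipschitz in $x$. By the Arzel\`a--Ascoli theorem $T$ is a compact map.

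\emph{A fixed point.} At a fixed point the fluxes $\int a(1,E,p_z)f$ are constant. Let $f_{\rm in}(\mathbf p)$ and $f_{\rm out}(\mathbf p)$ be the values at the ends where the momentum $\mathbf p$ enters and leaves. Then
\begin{equation}\label{inout}
\|af_{\rm out}\|=\|af_{\rm in}\|\le\Theta\|M_1\| .
\end{equation}
The damping rate is at most $2\bar b$ and the source is nonnegative, so
\begin{equation}\label{sandwich}
C_L^{-1}M_1\le f(x)\le C_Lf_{\rm out},\qquad C_L=\exp(4\bar bL^2).
\end{equation}
Thus the fixed points are bounded, uniformly in $\lambda$ and $\chi$. The map $T_0$ is constant. The Leray--Schauder theorem \cite[Theorem 11.6]{GT} states that a continuous compact map $X\times[0,1]\to X$ with these two properties has a fixed point at $\lambda=1$.

\emph{Entropy.} By Lemma \ref{kin}(b) and $k^0\ge s/(4P^0)$, the source is bounded in $L^{3/2}$ and has bounded support. Hence $f_{\rm out}$ has finite entropy and finite $m$. By (\ref{sandwich}), $f|\ln(f/M_1)|$ has an integrable majorant independent of $x$, and $\ln(f/M_1)$ is bounded below. Apply the chain rule to $h(f)$ for almost every $\mathbf p$ and integrate. The boundary and loss terms are integrable, and $Q_\chi^+\ln(f/M_1)$ has an integrable lower bound, so this term is integrable too. We may therefore symmetrize, which gives
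\begin{equation}\label{Hchi}
\partial_x\Phi_L=-\frac1{4(1+\rho)}\int\chi b\,(F-F_*)\ln\frac F{F_*}\,d\Gamma .
\end{equation}
Since $h\ge0$, the inflow data give $\Phi_L\le0$ at $x=-L$ and $\Phi_L\ge-\int h(\theta M_1)$ at $x=L$.

\emph{The normalization.} Suppose $\theta=1$. Then (\ref{Hchi}) vanishes, so $Q_\chi(f)=0$, $f=M_1$ and $d_L=0$. But the fixed point equation at $\theta=1$ requires $d_L(f(0))\ge\delta$. Suppose $\theta=\Theta$. Evaluating the constant flux $\int ap_zf$ at $x=L$ gives $d_L>1$. But the fixed point equation now requires $d_L(f(0))\le\delta$. Hence $1<\theta<\Theta$, and so $d_L(f(0))=\delta$.

\emph{Removing the cutoff.} Let $\chi\uparrow1$ on $U$ at fixed $L$. By (\ref{Hchi}), $\int|a|h(f_{\rm out})\le\int h(\Theta M_1)$. A collision raises $E^2+E'^2$ by at most $2EE'$, so $\partial_x\int aE^2f\le2\bar be^2$. This bounds $\int E^2f_{\rm out}$ independently of $\chi$. By (\ref{sandwich}), all $f(x)$ lie in one weakly compact subset of $L^1$ with bounded $m$. They are uniformly Lipschitz in $x$, so a subsequence converges weakly at every $x$, and we may assume that $\theta$ converges.

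On weakly compact sets $\|Q_\chi(f)-Q(f)\|_1\to0$ uniformly. By Lemma \ref{kin}(c) the limit solves (\ref{slabeq}). The bound on $m$ preserves $d_L(f(0))=\delta$. The bounds (\ref{inout}) and (\ref{sandwich}) persist, and so does the entropy bound, by convexity. The derivation of (\ref{Hchi}) therefore applies to the limit with $\chi=1$. This gives (\ref{H}).
\end{proof}

Return to the physical coordinate by $dz=dx/(1+\rho)$, keeping the origin. We obtain solutions $f_L$ of $a\,\partial_zf_L=Q(f_L)$. The total entropy production $\int D\,dz$ is bounded independently of $L$. The constant fluxes $(j,q,\Pi)=\int a(1,E,p_z)f_L$ are within $\delta+O(1/L)$ of those of $M_1$. For large $L$ we thus have
\begin{equation}\label{fl}
j\ge c,\qquad q-\Pi\ge c,\qquad\int E\mu^2f_L\le\Pi\le C .
\end{equation}
From here on $L$ is large, and constants do not depend on it.

\begin{lemma}\label{unif}
The function $J=\int|a|f_L$ is bounded uniformly in $z$ and $L$. On every interval $I$ in the slab with $|I|\le1$, and for all large $R$,
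\begin{equation}\label{loc}
\int_I(G+\rho^2+e^2)\,dz\le C,\qquad
\big|\{z\in I:f_L(z)\notin\K_R\}\big|\le CR^{-1/2}.
\end{equation}
The two ends of the slab tend to $\pm\infty$.
\end{lemma}

\begin{proof}
We have $q-\Pi=\int aE(1-\mu)f_L$ and $a(1-\mu)\le\sqrt{1-\mu^2}$. Hence
$$u:=\int E(1-\mu)f_L\ge c,\qquad\int|p_\perp|f_L\ge c .$$
Put $N_\pm=\int(1\pm\mu)f_L$ and $m_\pm=\int(1\pm\mu)E^2f_L$. Then
$$2G=N_+m_-+N_-m_+ .$$
Since $|a-\mu|\le1/2$ and $j>0$, we have $N_+\ge\rho/2$ and $N_-\le3N_+$. By Cauchy--Schwarz, $u^2\le N_-m_-\le6G$. Also $G^2\ge N_+m_-N_-m_+\ge u^2N_+m_+$ and $N_+m_-\le2G$. Together with $e\le\Pi+2u$, these inequalities give
\begin{equation}\label{alg}
G\ge c,\qquad e\le C\sqrt G,\qquad\rho\,m\le CG^2 .
\end{equation}

Let $Y=\int aWf_L$. By Lemma \ref{pov}, (\ref{fl}), (\ref{alg}) and $\rho\ge j\ge c$,
$$\partial_zY\le-cG+C,\qquad|Y|\le m\le CG^2 .$$
Thus $Y$ decreases wherever $|Y|$ exceeds a fixed constant. The inflow data bound $Y$ from above at the left end and from below at the right end. Following $Y$ forward from the left and backward from the right, we get $|Y|\le C$ throughout. Integration then gives $\int_IG\,dz\le C$.

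Next, (\ref{QD}) and Lemma \ref{graze} imply
$$|\partial_zJ|\le2\bar b\rho\sqrt D\le C(J\sqrt D+D).$$
As $J\ge j\ge c$, the function $\ln J$ varies by at most a constant on intervals of length at most one. By (\ref{inout}) it is bounded at the ends of the slab.

Suppose $\sup J\to\infty$ along a sequence $L\to\infty$. Then there are unit intervals in the slabs on which $\inf J\to\infty$. In each of them choose $z_L$ with $G+D\le C$. At these points $\rho\ge J\to\infty$. Rescale the distribution there by
$$g_L(\mathbf p)=\rho^{-4}f_L(z_L,\mathbf p/\rho).$$
This function has density $1$, second moment $\rho m\le C$ and entropy production $D/\rho^2\to0$. It satisfies $\int|p_\perp|g_L\ge c$, and its fluxes are $(j/\rho,q,\Pi)$. By Lemma \ref{comp} a subsequence tends to a J\"uttner state with zero number flux and positive energy flux. This contradicts (\ref{flux}), so $J\le C$.

Lemma \ref{graze} and (\ref{alg}) now give the first bound in (\ref{loc}). Chebyshev's inequality and $m\le CG^2$ give the second. Finally, each end $z_*$ of the slab satisfies $L=|\int_0^{z_*}(1+\rho)\,dz|\le C(1+|z_*|)$.
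\end{proof}

\begin{proof}[Proof of the Theorem]
\emph{The limit solves the Boltzmann equation.} By Lemmas \ref{graze} and \ref{unif}, $\rho_L^2\le C_\lambda+16D_L/\lambda$ for every $\lambda>0$. Hence the functions $\rho_L^2$ are uniformly integrable on bounded intervals. Since $\|Q(f_L)\|_1\le2\bar b\rho_L^2$, the maps $z\mapsto af_L(z)$ are equicontinuous in $L^1$.

By (\ref{loc}), every $z$ is within $CR^{-1/2}$ of a point where $f_L\in\K_R$. With equicontinuity and Lemma \ref{comp}, this shows that $af_L(z)$ is uniformly integrable and tight for each $z$. A diagonal subsequence therefore satisfies
$$af_L(z)\rightharpoonup\mu f(z)\quad\text{for every }z,$$
which defines $f\ge0$. In particular $f_L(z)\rightharpoonup f(z)$ on each set $|\mu|>t>0$. Fatou's lemma and (\ref{loc}) give the bound in (i).

If $f_L(z)\in\K_R$ along a further subsequence, then $f_L(z)\rightharpoonup f(z)$ on all of $\mathbb R^3$ along it, by Lemma \ref{comp}. Lemma \ref{kin}(c) and (\ref{loc}) thus show that $\int\varphi\,Q(f_L)\to\int\varphi\,Q(f)$ locally in measure in $z$, for every bounded $\varphi(\mathbf p)$. Uniform integrability of $\rho_L^2$ gives convergence in $L^1_{\rm loc}$. This proves the equation in (i). The continuity statements follow from $\|Q(f)\|\le C\|f\|^2$.

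\emph{Equilibrium where little entropy is produced.} Pass to a subsequence along which the fluxes converge. Let $M_1',M_2'$ be the states that Lemma \ref{states} assigns to the limit. By (\ref{H}) and Helly's theorem, we may also assume that $\Phi_L(z):=\Phi_L(f_L(z))$ converges at every $z$ to a bounded nonincreasing function $\Phi_\infty\le0$. For a closed unit interval $I$ put
$$
\mathcal E_L(I,M)=\sup_I\|af_L-\mu M\|+\sup_I|\Phi_L-\Phi(M)|+\int_I\|f_L-M\|\,dz .
$$
Suppose that the drop of $\Phi_L$ across unit intervals $I_L$ tends to zero along some sequence $L\to\infty$. We claim that $\mathcal E_L(I_L,M)\to0$ along a subsequence, with $M=M_1'$ or $M=M_2'$.

Indeed $\int_{I_L}D\,dz\to0$. By (\ref{loc}) there are a fixed $R$ and points $z_L\in I_L$ at which $f_L\in\K_R$ and $D\to0$. By Lemma \ref{comp}, a subsequence of $f_L(z_L)$ converges, in $\|\cdot\|$ and almost everywhere, to a J\"uttner state $M$. It has the limiting fluxes, so it is $M_1'$ or $M_2'$. For $K\ge1$,
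$$0\le h(f)\le f\ln_+(f/K)+f\,(\ln K+|\ln M_1|)+M_1 .$$
Along $f_L(z_L)$ the last two terms converge in $L^1$. By (\ref{peak}), the integral of the first has upper limit at most $CK^{-2/15}$. So $h(f_L(z_L))$ is uniformly integrable and tight, and $\Phi_L(z_L)\to\Phi(M)$.

By (\ref{QD}) and (\ref{loc}), $\int_{I_L}\|Q(f_L)\|\,dz\to0$. Hence both suprema in $\mathcal E_L$ tend to zero. So does the part of the last term with $|\mu|>t$, for any $t>0$. Where $f_L(z)\in\K_R$, the part with $|\mu|\le t$ is uniformly small for small $t$, by weak compactness and the bound on $m$. The remaining $z$ contribute at most $CR^{-1/4}$ by (\ref{loc}), and here $R$ may be taken arbitrarily large. This proves the claim.

Equivalently, for every $\epsilon>0$ there is $\epsilon'>0$ such that, for all large $L$, a drop of $\Phi_L$ below $\epsilon'$ across $I$ implies $\min_i\mathcal E_L(I,M_i')\le\epsilon$. Define $\mathcal E_\infty$ in the same way from $\mu f$, $\Phi_\infty$ and $f$. By weak lower semicontinuity and Fatou's lemma, the same implication holds for $\Phi_\infty$ and $\mathcal E_\infty$.

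The drop of $\Phi_\infty$ across $[x,x+1]$ tends to zero as $|x|\to\infty$. For small $\epsilon$, overlapping intervals must select the same state. Hence there are $M_-,M_+\in\{M_1',M_2'\}$ with
$$\mathcal E_\infty([x,x+1],M_\pm)\to0\quad(x\to\pm\infty),\qquad\Phi(M_\pm)=\Phi_\infty(\pm\infty).$$

\emph{The end states.} Suppose that $\Phi_\infty$ is constant. Then $\mathcal E_\infty$ vanishes on all unit intervals for a single $M\in\{M_1',M_2'\}$. Thus $f\equiv M$ and $\Phi(M)\le0$. The fluxes converge and $af_L(0)\rightharpoonup\mu M$, so the normalization gives $d(M)=\delta$. By Lemma \ref{states} this excludes $M=M_2'$. If $M=M_1'$, then $\Phi(M)\le0$ forces $M=M_1$ and $d(M)=0$. This is again a contradiction.

Therefore $\Phi(M_+)<\Phi(M_-)\le0$, and the two end states differ. Since $\Phi(M_2')<0\le\Phi(M_1')$, we must have $M_-=M_1'$ and $M_+=M_2'$. Finally, $\Phi(M_1')\le0$ forces $M_1'=M_1$, and hence $M_2'=M_2$. This proves (ii).
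\end{proof}

Two consequences bear on the simulations of \cite{Bo08}. First, if the cross section is divided by $\ell>0$, the profile becomes $f(z/\ell)$. By (i) and (ii), for every $Z>0$,
$$
\int_{-Z}^0\|f(z/\ell)-M_1\|\,dz+\int_0^Z\|f(z/\ell)-M_2\|\,dz\longrightarrow0\qquad(\ell\to0).
$$
Every compressive planar shock of the ideal massless gas is thus a limit of exact Boltzmann solutions. The particle current and the energy momentum tensor converge locally in the mean.

Second, an isotropic cross section may be adjusted locally so that the rest frame mean free path $\lambda_{\rm mfp}=1/(n\sigma)$ stays fixed, where $n=(\rho^2-j^2)^{1/2}$. Take the profile for $b=1$ and change the coordinate by $dy=\lambda_{\rm mfp}\,n\,dz$. The density $n$ is locally integrable and positive almost everywhere, and by (ii) its integral diverges at both ends. So $z\mapsto y$ is a bijection of the line, and this prescription also has shock profiles of every strength.

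The result has definite limits. We have not proved uniqueness or stability of the profile, a decay rate for its tails, or its formation from Riemann data. Continuity is shown for $\mu f$ in norm and for $f$ at almost every momentum, while the unweighted densities $\rho$ and $e$ are controlled only in the local mean. Screened Rutherford scattering and $2\leftrightarrow3$ processes lie outside the assumptions, and the extraction of the viscosity from elliptic flow in \cite{Bo08} is not addressed.

To summarize, a massless gas with binary collisions of the kind considered here carries a steady dissipative shock at every supersonic speed and for every size of the cross section. The critical shock speed found in finite moment theories has no counterpart in this Boltzmann equation.

\end{document}
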